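# Subspace Clustering without Distributional Assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the clustering of points that lie near $L$ subspaces of dimension $d$ and are placed arbitrarily, subject only to general position. For uniformly distributed points, a small affinity between the subspaces is known to make this problem tractable. We show that without such an assumption the problem has quasi-polynomial complexity. For every fixed bound $\alpha<1$ on the affinity, we give an algorithm that recovers the subspaces, stably under small noise, with time and sample size governed by $(dL)^{O(\log L)}$. Both are polynomial if $\alpha$ is polynomially small in $L$. Conversely, under subexponential hardness of the module learning with errors problem, no polynomial-time algorithm exists. This remains so if the affinity is below $1/(12\log N)$ for $N$ data points, the noise is exponentially small, and most points lie in large, polynomially conditioned clusters.

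## 1 Introduction

In subspace clustering one observes $N$ points in $\mathbb R^m$, each close to one of $L$ unknown subspaces, and has to find the subspaces and the points belonging to each. The problem arises in motion segmentation and in the clustering of images; see [3] for a survey.

Most guarantees for efficient algorithms concern the semi-random model, where the subspaces are fixed and the points are uniformly distributed on their unit spheres. Difficulty is then measured by the *affinity*, the root mean square of the cosines of the principal angles. Sparse subspace clustering (SSC) [4] makes no false connections when the affinity is $O(1/\log N)$ [5, 6]. Heckel and Bölcskei [1, 2] proved the same for thresholding-based subspace clustering (TSC), which only compares inner products. Their noiseless condition is that the affinity be at most $1/(12\log N)$. Under Gaussian data, moment methods handle even hyperplanes, in quasi-polynomial time [8] and, for mixtures of linear regressions, in polynomial time [9].

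Real data are not uniformly distributed, and far less is known about arbitrary points. The deterministic guarantees for SSC [5, 7] require certain correlations across clusters to stay below an inradius, which is at most of order $\sqrt{\log N/d}$. Generalized PCA [10] and RANSAC [11] need only forms of general position, but their cost is exponential in $L$ and in $d$, respectively. The algebraic method of [12] needs nondegeneracy conditions on tensor powers of the data. For a single subspace among outliers, Hardt and Moitra [13] gave an efficient algorithm when the inlier fraction exceeds $d/m$. Tensor powers lower this fraction to about $(d/m)^t$ for smoothed outliers [14]. The hardness result in [13] uses adversarial outliers and points that are not in general position.

This leaves open whether a small affinity makes subspace clustering easy, or whether the uniform distribution does.

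**Contributions:** We answer this question with an algorithm and a lower bound. The algorithm (Thm. 1) allows every affinity bounded away from one, intersecting subspaces, arbitrary points in general position, and small adversarial noise. Its running time is polynomial in $N$ once the clusters have $\exp(C\log^2(dL))$ points. The lower bound (Thm. 2 and Cor. 1) shows that $\exp((\log dL)^{3/2-\epsilon})$ points do not suffice for any polynomial-time algorithm, even under the affinity condition of [1]. Information-theoretically, $dL$ points per subspace are enough. The lower bound is conditional on a lattice assumption. It applies to all algorithms, including TSC and SSC.

Several ingredients come from earlier work. The algorithm uses the correlations on which TSC is built, and a relaxed form of radial isotropic position [15, 13]. We compute the latter by a shrinking iteration of the kind analyzed in [16]. The view of learning with errors as data on parallel hyperplanes is from [18], and polynomial feature maps were applied to such data in [19, 20]. The norm argument that separates our hyperplanes is the one behind full-diversity lattice codes [21].

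**Notation:** The norm $\|\cdot\|$ is Euclidean for vectors and spectral for matrices, $\mathbf P_V$ is the orthogonal projector onto $V$, and logarithms are natural. The letter $C$ denotes sufficiently large absolute constants, which may differ between occurrences.

## 2 Problem statement and the RWSC algorithm

The data set is $\mathcal X=\mathcal X_1\cup\dots\cup\mathcal X_L$, with $n_l=|\mathcal X_l|\ge0$ and $L\geq 2$. Each $\mathbf x\in\mathcal X_l$ is within distance $\eta$ of a unit vector $\mathbf y$ in a $d$-dimensional subspace $S_l$. We take the $\mathbf x$ to be unit vectors as well, since normalizing at most doubles $\eta$. Nothing is random. We assume that, for some $\alpha\in[1/L,1)$,
$$\operatorname{aff}(S_k,S_l):=\sqrt{\operatorname{tr}(\mathbf P_{S_k}\mathbf P_{S_l})/d}\le\alpha\qquad(k\ne l).$$

Some nondegeneracy is needed, since otherwise the points need not determine the subspaces.

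**Definition 1.** For $\delta\in(0,1]$ and $M\ge1$, the data are *$(\delta,M)$-spread* if, for every $l$ and every unit vector $\mathbf v\in S_l$, at most $M$ points of $\mathcal X_l$ satisfy $|\langle\mathbf v,\mathbf y\rangle|<\delta$.

The data are in *general position* if any $d$ or fewer of the $\mathbf y$ from one cluster are linearly independent. Such data are $(\delta,d)$-spread for some $\delta>0$. Moreover, if $n_l\geq dL$, then any $L$ subspaces of dimension $d$ that cover the $\mathbf y$ must include $S_l$.

Our algorithm, reweighting-based subspace clustering (RWSC), takes $d,L,\alpha,\delta,M,\eta$ as inputs. It uses the quantities
$$\gamma=1-\alpha^2,\quad \varepsilon=\frac\gamma{20},\quad\theta=\frac{\delta\gamma}{160},\quad t=\Big\lceil\frac{6\log L}{\log(1/\alpha)}\Big\rceil+5,$$
$$\psi(w)=\alpha^2+\gamma w,\qquad\lambda_*=(1+\varepsilon)\psi(1/2)/d,\qquad n_0=C_0d,$$
where $C_0$ is a large absolute constant. Let $\mathcal N(V)$ be the set of data points within distance $\theta$ of $V$. Given an invertible matrix $\mathbf A$, write $\tilde{\mathbf x}=\mathbf A\mathbf x/\|\mathbf A\mathbf x\|$.

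**The subroutine Scale$(\nu,\lambda)$.** Here $\nu$ is a probability distribution on the data. Start from $\mathbf A=\mathbf I$ and repeat the following $K=\lceil12\log(1/\theta)/(\varepsilon^2\lambda)\rceil$ times.

- If $\|\mathbb E_\nu\tilde{\mathbf x}\tilde{\mathbf x}^T\|\le(1+\varepsilon)\lambda$, return $\mathbf A$.
- Otherwise, take a top unit eigenvector $\mathbf v$ of this matrix and replace $\mathbf A$ by $(\mathbf I-\frac\varepsilon4\mathbf v\mathbf v^T)^{1/2}\mathbf A$.

If no matrix was returned, let $V_j$ be spanned by the right singular vectors of the $j$ smallest singular values of $\mathbf A$. Return a $V_j$ with $\nu(\mathcal N(V_j))>\lambda j$. We show in Appendix A that one exists.

**The RWSC algorithm.** Perform the following trial $\lceil125L(3dL/\varepsilon)^t\rceil$ times, stopping if no points remain.

**Step 1:** Let $\nu$ be uniform on the remaining points.

**Step 2:** Perform up to $t$ rounds. In each round, run Scale$(\nu,\lambda)$ for the values $\lambda=\lambda_*(1+\varepsilon)^{-i}\ge\alpha^2/d$, $i=0,1,\dots$.

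- If some call returns a matrix, take the matrix $\mathbf A$ for the smallest such $\lambda$. Draw $\mathbf z\sim\nu$, multiply each $\nu(\mathbf x)$ by $\langle\tilde{\mathbf x},\tilde{\mathbf z}\rangle^2$, and renormalize.
- Otherwise go to Step 3 with the subspace $V$ returned for $\lambda_*$.

Abandon the trial if all $t$ rounds produce a matrix.

**Step 3:** Draw $n_0$ points independently and uniformly from the remaining points in $\mathcal N(V)$. Let $\hat S$ be spanned by the top $d$ left singular vectors of the matrix they form. Accept $\hat S$ if more than $LM$ remaining points are within distance $3\eta\sqrt{n_0}/\delta$ of it. In that case, output $\hat S$ with the set $\hat{\mathcal X}$ of remaining points within distance $5\eta\sqrt{n_0}/\delta^2$ of it, and delete these points.

**Choice of $\alpha$:** Any upper bound on the affinities may be used. A smaller $\alpha$ gives fewer rounds but a stricter noise condition below.

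## 3 Performance guarantees

We count arithmetic operations, and treat a singular value decomposition as having polynomial cost.

**Theorem 1.** *Suppose that the data are $(\delta,M)$-spread, that the affinities are at most $\alpha$, and that*
$$\eta\le\theta^{\,C/(\gamma\alpha^2)}/\sqrt d.\tag{1}$$
*Then RWSC uses $(dL/\gamma)^{O(t)}\operatorname{poly}(N,m,\log(1/\delta))$ operations. Its outputs $(\hat S,\hat{\mathcal X})$ correspond to distinct indices $l$, and each satisfies*
$$\|\mathbf P_{\hat S}-\mathbf P_{S_l}\|\le C\sqrt d\,\eta/\delta^2,\qquad|\hat{\mathcal X}\,\triangle\,\mathcal X_l|\le2LM.$$
*With probability at least $0.99$, there is an output for every $l$ with*
$$n_l\ge n_*:=CMd^2L^3(2d)^t/\gamma.$$

*Proof.* See Appendix A. ∎

**The noiseless case:** For $\eta=0$ and points in general position, all large clusters have their subspaces recovered exactly. The conditioning of the data enters the running time only through $\log(1/\delta)$. For fixed $\alpha<1$ we have $t=O(\log L)$, so the dependence on $d$ and $L$ is quasi-polynomial. If $\alpha\le L^{-\kappa}$ for a fixed $\kappa>0$, then $t=O(1)$, and both time and sample size are polynomial.

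The mechanism is as follows. Suppose the heaviest cluster has weight $w$. The affinity bound lets Scale spread the data until no direction carries second moment much above $\psi(w)/d$. The heaviest cluster still occupies only $d$ dimensions, so squared correlations within it average about $1/d$ or more. Reweighting by a suitable point of this cluster therefore raises its weight to about $w/\psi(w)$. This multiplies the odds $w/(1-w)$ by $1/\alpha^2$. Once the weight is large, Scale fails and exposes the cluster.

**The noisy case:** For fixed $\alpha$, Cond. (1) allows adversarial noise that is polynomially small in $\delta$ and $1/d$. The estimation error is linear in the noise level.

**Comparison with TSC and SSC:** In the semi-random model, TSC is much faster than RWSC and tolerates much more noise [1]. Thm. 1 instead removes the distributional assumption and the inradius condition. We next show that a superpolynomial price for this cannot be avoided.

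## 4 Computational limits

Let $r$ be a power of two, $R=\mathbb Z[X]/(X^r+1)$, $k\ge2$, and $h=rk$. Let $q\equiv1\pmod{2r}$ be prime. In the module learning with errors problem (Module-LWE) [17], one must find a secret $\mathbf s\in R^k$ from independent samples
$$(\mathbf a,\ b=\langle\mathbf a,\mathbf s\rangle+e\bmod q).$$
Here $\mathbf a$ is uniform on $(R/qR)^k$ and independent of $e$. The coefficients of $\mathbf s$ and $e$ are discrete Gaussians of standard deviation $\sqrt h$, truncated at $\pm h$. Our reduction uses only that they are bounded by $h$.

Lattice reduction solves this problem in time $2^{\tilde O(h/\log q)}$; see [22] for the known attacks. We use the usual subexponential conjecture that this exponent cannot be improved polynomially.

**Assumption 1.** Let $k=r\to\infty$ and $q=q(r)\le2^r$. For every fixed $\epsilon>0$, no classical randomized algorithm finds $\mathbf s$ with probability $1/2$ in time $2^{(h/\log q)^{1-\epsilon}}$.

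The reduction itself is unconditional.

**Theorem 2.** *Let $h\ge C$, let $c$ be an integer with $1\le c\le r/4$, and set $L=h^{7r}$. There are dimensions $d$ and $m\le d^2$, with $\log d=\Theta(ck\log h)$, for which the following holds. Suppose that*
$$N\ge(dL)^C,\qquad q\ge\max\{h^C,\,N^{32c^2/r}\}.\tag{2}$$
*Then a randomized reduction maps $N$ Module-LWE samples to $N$ unit vectors in $\mathbb R^m$, computable to $B$ bits in time $\operatorname{poly}(N,B,\log q)$. With probability at least $9/10$, these vectors have the following properties.*

*i. Each lies in exactly one of at most $L$ subspaces of dimension $d$, whose pairwise affinities are at most $2^{-c}$.*

*ii. They are in general position, and are $(\delta,d)$-spread with $\log(1/\delta)\le\operatorname{poly}(N,\log q)$.*

*iii. At least $90\%$ of them lie in clusters with $n_l\ge\sqrt N$ and $\frac1{n_l}\sum_{\mathbf y\in\mathcal X_l}\mathbf y\mathbf y^T\succeq d^{-26}\mathbf P_{S_l}$.*

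*iv. From the indices of any $\lceil\log d\rceil$ points of one cluster, $\mathbf s$ can be computed in polynomial time.*

*Proof.* See Appendix B. ∎

Say that an algorithm *solves* a class of instances if, with probability $2/3$, it names $\lceil\log d\rceil$ points from one cluster. This is much weaker than clustering the data. The algorithm may request any polynomial number of bits of each coordinate, so the noise can be exponentially small.

**Corollary 1.** *Under Assumption 1, consider instances of $L$ subspaces with properties ii and iii. Fix $\epsilon\in(0,1/2)$ and $A\ge C$.*

*(a) No algorithm with running time $\exp((\log N)^{2-\epsilon})$ solves those with $N=\lceil(dL)^A\rceil$ and affinity at most $1/(12\log N)$.*

*(b) No $\operatorname{poly}(N)$-time algorithm solves those with $N=\lceil\exp((\log dL)^{3/2-\epsilon})\rceil$ and affinity at most $1/(12\log N)$.*

*(c) No $\operatorname{poly}(N)$-time algorithm solves those with $N=\lceil(dL)^A\rceil$ and affinity at most $\exp(-(\log N)^{1/6})$.*

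*Proof.* Take $k=r$, so that $\log(dL)=\Theta(cr\log r)$. Take a prime $q\equiv1\pmod {2r}$ satisfying (2), with $\log q$ within a constant factor of the bound there. Such a prime exists by the quantitative form of Linnik's theorem. Choose the parameters as follows, suppressing factors $r^{o(1)}$ in the last two columns.

| Case | $c$ | $\log N$ | $h/\log q$ |
|---|---|---|---|
| (a) | $\lceil2\log_2r\rceil$ | $r$ | $r^2$ |
| (b) | $\lceil2\log_2r\rceil$ | $r^{3/2-\epsilon}$ | $r^{3/2+\epsilon}$ |
| (c) | $\lceil r^{0.22}\rceil$ | $r^{1.22}$ | $r^{1.34}$ |

In each case $2^{-c}$ is below the stated affinity for large $r$. By Thm. 2, an algorithm as in the statement would find $\mathbf s$ with probability at least $3/5$. The logarithm of the total running time would be at most $(h/\log q)^{1-\epsilon'}$ for some $\epsilon'>0$, contradicting Assumption 1. ∎

To exclude polynomial time in (a), it suffices that Module-LWE with quasi-polynomial modulus require time $2^{h^{0.51}}$.

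The instances in (b) meet every hypothesis of Thm. 1 except the bound on the cluster sizes. Thus the number of points needed for polynomial-time clustering lies between $\exp((\log dL)^{3/2-\epsilon})$ and $\exp(O(\log^2dL))$. We do not determine the exponent between $3/2$ and $2$. Nor do we locate the affinity at which polynomially many points begin to suffice; it lies between the bound in (c) and a negative power of $L$. The hard instances also contain some small clusters, and we do not prove hardness for clusters of equal size.

## Appendix A: Proof of Thm. 1

Deleting points preserves Definition 1, so $\mathcal X$ may denote the remaining points. For a distribution $\nu$ on $\mathcal X$, put $w=\max_l\nu(\mathcal X_l)\ge1/L$. Call $\nu$ *flat* if
$$\nu(\mathbf x)\le\varepsilon/(2dL^2M)\quad\text{for all }\mathbf x.$$
Cond. (1) implies
$$\eta\le\theta,\qquad\eta\le\tfrac\varepsilon{10}\,\delta\,\theta^{2/(\varepsilon\alpha^2)},\qquad5\eta\sqrt{n_0}/\delta^2\le\theta.\tag{3}$$

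**Step 1: Few clusters are near a small subspace.** Suppose more than $M$ points of $\mathcal X_l$ are within distance $\rho$ of a subspace $V$. Then
$$\|\mathbf P_{V^\perp}\mathbf P_{S_l}\|\le(\rho+\eta)/\delta.\tag{4}$$
Indeed, let $\mathbf v\in S_l$ be a top right singular vector of this matrix. One of the points has $|\langle\mathbf v,\mathbf y\rangle|\ge\delta$, and so $\rho+\eta\ge\|\mathbf P_{V^\perp}\mathbf y\|\ge\delta\|\mathbf P_{V^\perp}\mathbf P_{S_l}\|$.

Say that $V$ *captures* $l$ if $|\mathcal N(V)\cap\mathcal X_l|>M$. The right side of (4) is then at most $2\theta/\delta=\varepsilon/4$. Suppose $V$ has dimension $j$ and captures a set $I$ of $i\ge1$ clusters. By the Cauchy–Schwarz inequality,
$$\Big(1-\frac{\varepsilon^2}{16}\Big)id\le\operatorname{tr}\Big(\mathbf P_V\sum_{l\in I}\mathbf P_{S_l}\Big)\le\sqrt j\,\sqrt{id\,(1+(i-1)\alpha^2)}.$$
Hence
$$j\ge\frac d{(1+\varepsilon/2)\,\psi(1/i)}.\tag{5}$$
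In particular, a subspace of dimension at most $1/\lambda_*$ captures at most one cluster. Note that $1/\lambda_*>d$.

The captured clusters have total weight at most $\min(1,iw)$. Considering $i\le1/w$ and $i>1/w$ separately shows that $\min(1,iw)\,\psi(1/i)\le\psi(w)$. If $\nu$ is flat, the other clusters contribute at most $\varepsilon/(2dL)\le\varepsilon\psi(w)/(2d)$ to $\nu(\mathcal N(V))$. Since $\mathcal N(\{0\})$ is empty, a flat $\nu$ satisfies
$$\nu(\mathcal N(V))\le(1+\varepsilon)\,\psi(w)\,\dim(V)/d\qquad\text{for all }V.\tag{6}$$

**Step 2: The subroutine.** Put $\mu=\varepsilon/4$. Each update keeps $\|\mathbf A\|\le1$ and multiplies $\|\mathbf A\mathbf x\|^2$ by $1-\mu\langle\mathbf v,\tilde{\mathbf x}\rangle^2$. It therefore increases $-\mathbb E_\nu\log\|\mathbf A\mathbf x\|^2$ by more than $\mu(1+\varepsilon)\lambda$. It increases $-\log(\det\mathbf A)^2$ by $-\log(1-\mu)\le\mu(1+\varepsilon/3)$. A returned matrix has had fewer than $K$ updates, so
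$$\det\mathbf A\ge\theta^{2/(\varepsilon\lambda)}.\tag{7}$$

Suppose that after $K$ updates we had $\nu(\mathcal N(V_j))\le\lambda j$ for all $j$. Let $s_1\le\dots\le s_m\le1$ be the singular values of $\mathbf A$, and let $j(\mathbf x)\ge1$ be the least $j$ with $\mathbf x\in\mathcal N(V_j)$. Then $\|\mathbf A\mathbf x\|\ge\theta s_{j(\mathbf x)}$. The numbers $\log(1/s_j)$ are nonnegative and nonincreasing, so summation by parts gives
$$-\mathbb E_\nu\log\|\mathbf A\mathbf x\|^2\le2\log(1/\theta)-\lambda\log(\det\mathbf A)^2.$$
It follows that $\frac{2\varepsilon}3K\mu\lambda<2\log(1/\theta)$, contradicting the choice of $K$. So Scale is well defined. By (6), it returns a matrix whenever $\nu$ is flat and $\lambda\ge(1+\varepsilon)\psi(w)/d$.

**Step 3: One round.** Let $\nu$ be flat and suppose the round produces a matrix $\mathbf A$. By Step 2 and the spacing of the values of $\lambda$, the value used satisfies
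$$\alpha^2/d\le\lambda\le(1+\varepsilon)^2\,\psi(\min(w,1/2))/d.$$

Let $l$ be a heaviest cluster and let $\nu_l$ be $\nu$ conditioned on $\mathcal X_l$. The min-max principle and (7) give
$$\|\mathbf A\mathbf P_{S_l}\|\ge s_d\ge(\det\mathbf A)^{1/d}\ge\theta^{2/(\varepsilon\alpha^2)}.$$
Apply Definition 1 to a top right singular vector of $\mathbf A\mathbf P_{S_l}$. It shows that all but $M$ points of $\mathcal X_l$ have $\|\mathbf A\mathbf y\|\ge\delta\theta^{2/(\varepsilon\alpha^2)}$. By (3), these points have $\tilde{\mathbf x}$ within distance $\varepsilon/9$ of the $d$-dimensional space $\mathbf AS_l$. The exceptional points have $\nu_l$-weight at most $\varepsilon/4$.

Set $\boldsymbol\Sigma=\mathbb E_{\nu_l}\tilde{\mathbf x}\tilde{\mathbf x}^T$ and $f(\mathbf z)=\tilde{\mathbf z}^T\boldsymbol\Sigma\tilde{\mathbf z}\le1$. Then
$$\mathbb E_{\nu_l}f=\operatorname{tr}\boldsymbol\Sigma^2\ge\frac{(\operatorname{tr}\mathbf P_{\mathbf AS_l}\boldsymbol\Sigma)^2}d\ge\frac{1-0.6\,\varepsilon}d.$$
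Call the draw *good* if $\mathbf z\in\mathcal X_l$ and $f(\mathbf z)\ge(1-\varepsilon)/d$. This has probability at least $0.4\,\varepsilon w/d\geq\varepsilon/(3dL)$.

The normalizing constant is $Z=\mathbb E_\nu\langle\tilde{\mathbf x},\tilde{\mathbf z}\rangle^2\le(1+\varepsilon)\lambda$, and the new weight of $\mathcal X_l$ is $wf(\mathbf z)/Z$. Since $(1+\varepsilon)^3/(1-\varepsilon)\le1+\gamma/4$, the largest weight after a good draw satisfies
$$w'\ge\frac w{(1+\gamma/4)\,\psi(\min(w,1/2))}\ge\frac w{1-\gamma/4}.\tag{8}$$
The weight of each point grows by a factor of at most $1/Z\le2d\,w'/w$.

**Step 4: One trial.** Suppose $|\mathcal X|\ge n_*/2$. After at most $t$ good draws, the last bound telescopes to
$$\nu(\mathbf x)\le L(2d)^t/|\mathcal X|.\tag{9}$$
By induction, $\nu$ therefore stays flat as long as the draws are good.

There cannot be $t$ consecutive good draws, because $w$ would exceed one.

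- If $\alpha\ge1/4$, then $\gamma\ge\frac23\log(1/\alpha)$. By (8), the weight would be at least $e^{\gamma t/4}/L>1$.
- If $\alpha<1/4$, then (8) gives $w'\ge w/\alpha$ as long as $w\le\alpha^2$. So $w>\alpha^2$ after at most $\lceil\log L/\log(1/\alpha)\rceil$ draws. One more draw gives $w\ge0.4$, and four more give $w\ge0.4\,(64/49)^4>1$.

Thus, with probability at least $(\varepsilon/(3dL))^t$, the trial reaches Step 3 of the algorithm with (9) valid.

The subspace $V$ then has $\dim V<1/\lambda_*$ and $\nu(\mathcal N(V))>\lambda_*\ge1/(2d)$. By (9), $|\mathcal N(V)|\ge10n_0LM$. By (5), all but $LM$ of these points belong to one cluster $\mathcal X_l$. With probability at least $9/10$, all $n_0$ sampled points are in $\mathcal X_l$.

For unit $\mathbf v\in S_l$, consider the sets $\{\mathbf x\in\mathcal N(V)\cap\mathcal X_l:|\langle\mathbf v,\mathbf y\rangle|\ge\delta\}$. Each contains at least half of $\mathcal N(V)$, and they form a family of VC dimension $O(d)$. The $\epsilon$-net theorem [23] states that a sample whose size is a large constant times the VC dimension meets all such sets with probability at least $9/10$.

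On both events, the matrix $\mathbf Y$ of noiseless sampled points has column space $S_l$ and $d$th singular value at least $\delta$. The noisy matrix differs from it by at most $\eta\sqrt{n_0}$ in norm. Hence $\|\mathbf P_{\hat S^\perp}\mathbf Y\|\le2\eta\sqrt{n_0}$. All of $\mathcal X_l$ is therefore within distance $3\eta\sqrt{n_0}/\delta$ of $\hat S$, and $\hat S$ is accepted. So a trial produces an output with probability at least $\frac45(\varepsilon/(3dL))^t$.

**Step 5: All trials.** Consider any accepted $\hat S$. Some cluster $l$ has more than $M$ points in the acceptance test. Since the dimensions are equal, (4) gives $\|\mathbf P_{\hat S}-\mathbf P_{S_l}\|\le4\eta\sqrt{n_0}/\delta^2$. All remaining points of $\mathcal X_l$ are therefore deleted. By (3) and (5), at most $M$ points of each other cluster are deleted.

This proves the claims about individual outputs and shows that there are at most $L$ of them. While a cluster with $n_l\ge n_*$ has no output, at least $n_*-LM\ge n_*/2$ points remain, so Step 4 applies. The expected number of trials needed is at most $\frac54L(3dL/\varepsilon)^t$, and Markov's inequality gives the stated probability. The operation count follows from $K=O(dL^2\gamma^{-2}\log(1/\theta))$. ∎

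## Appendix B: Proof of Thm. 2

We first turn the samples into points on parallel hyperplanes, in $r/2$ low-dimensional spaces at once. A polynomial feature map then turns the hyperplanes into nearly orthogonal subspaces.

Let $\zeta=e^{\mathrm i\pi/r}$ and $\sigma_j(f)=f(\zeta^{2j-1})$ for $f\in R$ and $1\le j\le r/2$. These maps and their conjugates are all the complex embeddings of $R$. Write $f^+=f(X)+f(X^{-1})$, so that $\sigma_j(f^+)=2\operatorname{Re}\sigma_j(f)$. Let $|f|_\infty$ be the largest absolute value of a coefficient, and put $g=h^{120}$.

Let $H_n$ be the Hermite polynomials, orthonormal for the standard Gaussian, and let $G_n(x,y)=\sum_{i\le n}H_i(x)H_i(y)$. We use their recurrences and three classical facts: the bound $|H_n(x)|\le e^{x^2/4}$ [24], the Christoffel–Darboux formula
$$G_n(x,y)=\sqrt{n+1}\,\frac{H_{n+1}(x)H_n(y)-H_n(x)H_{n+1}(y)}{x-y},$$
and the asymptotics [25, Sec. 8.22], uniform for $|x|\le1$,
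$$H_n(x)=\Big(\frac2{\pi n}\Big)^{1/4}e^{x^2/4}\Big[\cos\Big(x\sqrt{n+\tfrac12}-\frac{n\pi}2\Big)+O(n^{-1/2})\Big].$$
The phases for consecutive $n$ differ by $\pi/2+o(1)$. So the last two facts give, for $|x|,|y|\le1$,
$$|G_n(x,y)|\le C/|x-y|,\qquad G_n(x,x)\ge\sqrt{n+1}/C.\tag{10}$$

**Step 1: Labels.** Put $p=4h+1$ and $\tau=\lfloor q/p\rfloor$. Given a sample $(\mathbf a,b)$, let $\tilde{\mathbf a}$ and $b_0$ represent $\tau\mathbf a$ and $\tau b$ with coefficients in $(-q/2,q/2)$. The vector $\tilde{\mathbf a}$ is still uniform. Set $\tilde b=b_0+qf$, where $f$ has independent coefficients uniform on the integers in $[-h^4,h^4]$. Then
$$\tilde b-\langle\tilde{\mathbf a},\mathbf s\rangle=\tau e+qw,\qquad w\in R.$$
Here $w-f$ is determined by $(\tilde{\mathbf a},e)$ and satisfies $|w-f|_\infty\le h^2$, because $|\langle\tilde{\mathbf a},\mathbf s\rangle|_\infty\le h^2q/2$.

Define the *label* of the sample, unknown to the reduction, as $\ell=e^++pw^+$. We have $|\ell|_\infty\le h^6$, so there are at most $L$ labels. Since $|e^+|_\infty<p/2$, the label determines $e^+$ and $w^+$. It therefore determines
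$$\xi(\ell):=(\tilde b-\langle\tilde{\mathbf a},\mathbf s\rangle)^+=\tau\ell+(q-\tau p)w^+.\tag{11}$$

For each $j$, form the point
$$\mathbf u_j=\Big(\frac{g^4}q\big(\operatorname{Re}\sigma_j(\tilde a_i),\operatorname{Im}\sigma_j(\tilde a_i)\big)_{i\le k},\ \frac{\operatorname{Re}\sigma_j(\tilde b)}{qh^6}\Big)\in\mathbb R^{2k+1}.$$
Call its first $2k$ entries the *free coordinates*. By (11), its last entry is $\sigma_j(\xi(\ell))/(2qh^6)$ plus a linear function of the free coordinates. This function does not depend on $\ell$ and has norm at most one. Thus $\mathbf u_j$ lies on a hyperplane
$$A_j(\ell)=\{\mathbf u:\langle\mathbf v_j,\mathbf u\rangle=\kappa_j(\ell)\},\qquad\kappa_j(\ell)=\frac{\sigma_j(\xi(\ell))}{2qh^6\beta_j}.$$
The unit vector $\mathbf v_j$ and the number $\beta_j\in[1,2]$ do not depend on $\ell$. Also $|\kappa_j(\ell)|\le1$, since $|\xi(\ell)|_\infty\le5qh^4$.

Now let $\ell\ne\ell'$. Each $|\sigma_j(\ell-\ell')|$ is at most $h^7$. Their product is at least one, because its square is the absolute value of the norm of a nonzero algebraic integer. So at least $7/8$ of the indices $j$ have $|\sigma_j(\ell-\ell')|\ge h^{-49}$. The last term in (11) contributes at most $20h^6$ to $|\sigma_j(\xi(\ell)-\xi(\ell'))|$, while $\tau\ge q/(6h)$ and $q\ge h^C$. Therefore
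$$|\kappa_j(\ell)-\kappa_j(\ell')|\ge h^{-58}\quad\text{for at least }7/8\text{ of the }j.\tag{12}$$

**Step 2: The data points.** For $\mathbf u\in\mathbb R^{2k+1}$, let $\phi(\mathbf u)$ list the products $\prod_iH_{n_i}(u_i)$ of total degree at most $g$. Linear functionals of $\phi(\mathbf u)$ are exactly the polynomials in $\mathbf u$ of degree at most $g$. Let $T_j(\ell)$ be the span of $\phi(A_j(\ell))$.

Let $J$ range over the $Q=\binom{r/2}c\ge2$ subsets of $\{1,\dots,r/2\}$ of size $c$. Define
$$\Phi_J=\bigotimes_{j\in J}\phi(\mathbf u_j),\qquad\mathbf Y=\bigoplus_J\frac{z_J}{D_J}\Phi_J,\qquad\mathbf y=\frac{\mathbf Y}{\|\mathbf Y\|}.$$
Here $D_J$ is a power of two in $[\|\Phi_J\|,4\|\Phi_J\|]$. The $z_J$ are drawn independently for every sample and every $J$. They are uniform on a symmetric set of at least $N^{d+2}$ dyadic rationals in $\pm[1,2]$, of bit length $O(d\log N)$, where $d$ is computed in Step 3.

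A sample with label $\ell$ gives a point of
$$S_\ell=\bigoplus_J\bigotimes_{j\in J}T_j(\ell).$$
This point lies in no other $S_{\ell'}$. Otherwise $\phi(\mathbf u_j)\in T_j(\ell')$ for all $j$, so the polynomial $\langle\mathbf v_j,\mathbf u\rangle-\kappa_j(\ell')$ would vanish at every $\mathbf u_j$, contradicting (12).

**Step 3: Dimension and affinity.** A rotation of $\mathbf u$ acts orthogonally on $\phi(\mathbf u)$, because it preserves the Gaussian measure and the degree. So we may use coordinates $\mathbf u=(\mathbf u',\kappa)$ in which $\mathbf v_j$ is the last axis. Then
$$\phi(\mathbf u',\kappa)=\sum_{\mathbf n\in\mathbb N^{2k},\,|\mathbf n|\le g}H_{\mathbf n}(\mathbf u')\,\mathbf t_{\mathbf n}(\kappa),\qquad\mathbf t_{\mathbf n}(\kappa)=\mathbf e_{\mathbf n}\otimes(H_i(\kappa))_{i\le g-|\mathbf n|},\tag{13}$$
where $H_{\mathbf n}$ is the product of the $H_{n_i}$. The vectors $\mathbf t_{\mathbf n}(\kappa_j(\ell))$ have disjoint supports and norm at least one, and they form a basis of $T_j(\ell)$. Hence $T_j(\ell)$ has dimension $d_0=\binom{g+2k}{2k}$, and
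$$d=Qd_0^c,\qquad g^{ck}\le d\le g^{3ck},\qquad m\le g^cd\le d^2.$$
Since $m,g\le N$, the points can be computed in the stated time.

The principal cosines between $T_j(\ell)$ and $T_j(\ell')$ are
$$\frac{|G_n(\kappa,\kappa')|}{\sqrt{G_n(\kappa,\kappa)\,G_n(\kappa',\kappa')}},\qquad n=g-|\mathbf n|,$$
with $\kappa=\kappa_j(\ell)$ and $\kappa'=\kappa_j(\ell')$. Each value of $n$ accounts for at most a fraction $2k/g$ of the indices $\mathbf n$. For $j$ as in (12), the bounds (10) give
$$\operatorname{aff}^2(T_j(\ell),T_j(\ell'))\le\frac{2k}g\sum_{n=0}^g\frac{Ch^{116}}{n+1}\le\frac18.$$
The average of these squared affinities over all $j$ is thus at most $1/4$. Squared affinities multiply under tensor products and are averaged under orthogonal sums of equal dimension. By Maclaurin's inequality, $\operatorname{aff}^2(S_\ell,S_{\ell'})\le4^{-c}$. This proves property i.

**Step 4: Polynomials rarely vanish.** Let $F$ be a fixed nonzero polynomial of degree at most $cg$ in the free coordinates of $(\mathbf u_j)_{j\in J}$. We claim that
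$$\mathrm P[F=0]\le N^{-4}.\tag{14}$$

After an invertible linear substitution, $F$ is a complex polynomial in the values $\tilde a_i(\zeta^v)$, where $v$ ranges over a set $\mathcal J$ of $2c$ odd residues modulo $2r$. These values lie in $\mathbb Q(\zeta)$. Expand the coefficients of $F$ in a basis of their span over $\mathbb Q(\zeta)$. If $F$ vanishes, so does each component. We may therefore assume that the coefficients lie in $\mathbb Q(\zeta)$.

Let $\omega\in\mathbb F_q$ have order $2r$. By the Chinese remainder theorem, the values $\tilde a_i(\omega^v)$, for $i\le k$ and odd $v$ modulo $2r$, are independent and uniform on $\mathbb F_q$. For odd $u$, the map $\zeta\mapsto\omega^u$ is reduction modulo a prime ideal of $\mathbb Z[\zeta]$. Scale $F$ so that it is integral at this prime and has a nonzero reduction. If $F$ vanishes, this reduction vanishes at $(\tilde a_i(\omega^{uv}))_{i\le k,\,v\in\mathcal J}$. By the Schwartz–Zippel lemma, this has probability at most $cg/q\le q^{-1/2}$.

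Each set $u\mathcal J$ meets $u'\mathcal J$ for at most $4c^2$ values of $u'$. So we can choose at least $r/(4c^2)$ values of $u$ for which these sets are disjoint. The corresponding events are independent. Hence $\mathrm P[F=0]\le q^{-r/(8c^2)}$, and (14) follows from (2).

**Step 5: General position.** Fix $J$ and $1\le\rho<d_0^c$, and condition on $\rho$ samples with a common label $\ell$. Their vectors $\Phi_J$ span a proper subspace of $\bigotimes_{j\in J}T_j(\ell)$. So some polynomial of degree at most $cg$ vanishes whenever $\Phi_J$ is in this span, but not on all of $\prod_{j\in J}A_j(\ell)$. Eliminate the last coordinates using the equations of the hyperplanes. By (14), a further sample has label $\ell$ and $\Phi_J$ in this span with probability at most $N^{-4}$.

By a union bound, outside an event of probability $Q\sum_{\rho\ge1}N^{2\rho}N^{-4\rho}\le2/N$, no such span contains $\rho$ further samples of its label. Then, for every set $I$ of samples with a common label and every $J$, the vectors $\Phi_J$ have rank at least $\min(d_0^c,|I|/2)$. If $|I|\le d$, the sum of these ranks over $J$ is at least $\min(d,Q|I|/2)\ge|I|$.

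Rado's theorem [26] states that finitely many subspaces admit linearly independent representatives if every $i$ of them span at least $i$ dimensions. Apply it to the spaces $\bigoplus_J\mathbb R\Phi_J$ of at most $d$ samples with a common label. It shows that some maximal minor of their vectors $\mathbf Y$ is a nonzero polynomial of degree at most $d$ in the $z_J$. By the Schwartz–Zippel lemma and a union bound over at most $N^d$ sets, the points are in general position except with further probability $d/N^2$.

Apart from the normalizing factors $\sqrt{n!}$ of the Hermite polynomials, the entries of $\mathbf Y$ lie in $\mathbb Q(\zeta)$ and have bit length $\operatorname{poly}(N,\log q)$. Taking the field norm shows that every nonzero minor has absolute value at least $2^{-\operatorname{poly}(N,\log q)}$. A bound of the same form follows for the least singular value of any $d$ points of one cluster. This proves property ii.

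**Step 6: Conditioning.** Call a sample *interior* if $|w|_\infty\le h^4-h^2$. This fails with probability at most $1/h$. Given $(\tilde{\mathbf a},e)$, each interior value of $w$ has the same probability $(2h^4+1)^{-r}$.

Call a label *regular* if its probability is at least $1/(hL)$ and at least half of this comes from interior samples. The other labels have total probability at most $3/h$. Given a regular label, every event concerning $\tilde{\mathbf a}$ has at least half its unconditional probability.

Fix a regular $\ell$, a set $J$, and a unit vector $\mathbf v\in\bigotimes_{j\in J}T_j(\ell)$. Let $\mathbf u'\in\mathbb R^{2ck}$ collect the coordinates from (13) for $j\in J$, and set
$$F(\mathbf u')=\langle\mathbf v,\Phi_J\rangle\,e^{-\|\mathbf u'\|^2/4}.$$
By (13), $\int F^2\ge1$. The bound on $|H_n|$ and $|\kappa_j|\le1$ give
$$\langle\mathbf v,\Phi_J\rangle^2/\|\Phi_J\|^2\ge F(\mathbf u')^2/(me^{c/2}).\tag{15}$$

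*The function $F$ is large on a ball.* On a line parallel to an axis, $F$ is a combination $f$ of the functions $\chi_n=H_n(x)e^{-x^2/4}$ with $n\le g$. They are orthogonal, are bounded by one, and satisfy
$$x\chi_n=\sqrt{n+1}\,\chi_{n+1}+\sqrt n\,\chi_{n-1},\qquad2\chi_n'=\sqrt n\,\chi_{n-1}-\sqrt{n+1}\,\chi_{n+1}.$$
So $\|xf\|_2$ and $\|f'\|_2$ are at most $2\sqrt{g+1}\,\|f\|_2$. In particular, at least $3/4$ of $\int f^2$ comes from $|x|\le4\sqrt{g+1}$, and thus $\|f\|_2^2\le11\sqrt{g+1}\,\|f\|_\infty^2$. The sup norms of $xf$ and $f'$ are at most $\sqrt{g+2}$ times their $L^2$ norms, hence at most $g^2\|f\|_\infty$.

Restricting the range of integration one variable at a time gives $\|F\|_\infty^2\ge g^{-2ck}\ge d^{-2}$. A maximizer of $|F|$ has all coordinates at most $g^2$ in absolute value. Moreover, $|F|\ge\|F\|_\infty/2$ within distance $g^{-3}$ of it.

*This ball is hit often.* The hyperplanes have slope at most one. So $\mathbf u'$ lies in the ball if the free coordinates are within $g^{-3}/2$ of a certain target of norm at most $g^3$. The free coordinates coming from $\tilde a_i$ are $(g^4/q)\sqrt{r/2}\;\boldsymbol\Pi\tilde a_i$, where $\boldsymbol\Pi$ is a $2c\times r$ matrix with orthonormal rows acting on the coefficient vector. With $\rho=q/g^8\ge\sqrt r$, it therefore suffices that
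$$\|\boldsymbol\Pi\tilde a_i-\mathbf p_i\|\le2\rho\quad\text{for all }i\le k,$$
for certain vectors $\mathbf p_i$ of norm at most $q/(2r)$.

We may obtain $\tilde a_i$ by rounding a vector $\mathbf U$ that is uniform on the cube $[-q/2,q/2]^r$. The range of $\boldsymbol\Pi\mathbf U$ is covered by $g^{18c}$ balls of radius $\rho$. By Anderson's inequality [27], a centered ball is at least as likely as any of its translates. Hence $\mathrm P[\|\boldsymbol\Pi\mathbf U\|\le\rho]\ge g^{-18c}$.

Shrink this event by the factor $1-1/r$ and translate it by $\boldsymbol\Pi^T\mathbf p_i$. The result stays in the cube and keeps at least a quarter of its volume. So $\mathrm P[\|\boldsymbol\Pi\mathbf U-\mathbf p_i\|\le\rho]\ge g^{-19c}$. Since the $\tilde a_i$ are independent, the ball is hit with probability at least $d^{-19}/2$ given $\ell$.

*Conclusion.* By (15), the conditional mean of $\langle\mathbf v,\Phi_J\rangle^2/\|\Phi_J\|^2$ is at least $d^{-24}$. The signs of the $z_J$ make different blocks of $\mathbf y$ uncorrelated, and $\|\mathbf Y\|^2\le4Q$. Therefore
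$$\mathbb E[\mathbf y\mathbf y^T\mid\ell]\succeq\frac{d^{-24}}{64Q}\mathbf P_{S_\ell}\succeq d^{-25}\mathbf P_{S_\ell}.$$
The matrix Chernoff bound [28] states that, for $n$ i.i.d. unit vectors in dimension $d$ whose second-moment matrix has least eigenvalue at least $\mu$, the empirical least eigenvalue is below $\mu/2$ with probability at most $de^{-n\mu/8}$.

As $N\ge(dL)^C$, except with probability $O(1/h)$ every regular label occurs at least $\sqrt N$ times and satisfies the bound in property iii. By Markov's inequality, regular labels hold $90\%$ of the samples except with probability $30/h$. This proves property iii.

**Step 7: Recovering the secret.** Suppose the free coordinates of $\mathbf u_1$ for some $4k+1$ samples do not affinely span $\mathbb R^{2k}$. Then $2k+1$ of them lie in the affine hull of the other $2k$, which is a proper affine subspace. By (14), the probability that this happens for any choice of samples is at most $N^{4k+1}N^{-4(2k+1)}\le1/N$.

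Otherwise, take any $\lceil\log d\rceil\ge4k+1$ samples with a common label. Consider the requirement that $(\tilde b-\langle\tilde{\mathbf a},\mathbf s'\rangle)^+$ be the same for all of them. This is a rational linear system in the coefficients of $\mathbf s'\in(\mathbb Q[X]/(X^r+1))^k$, and $\mathbf s$ solves it by (11).

For any solution $\mathbf s'$, the number $\operatorname{Re}\sigma_1(\langle\tilde{\mathbf a},\mathbf s-\mathbf s'\rangle)$ is the same for all these samples. Their free coordinates affinely span $\mathbb R^{2k}$, so $\sigma_1(\mathbf s-\mathbf s')=\mathbf 0$ and hence $\mathbf s'=\mathbf s$. Gaussian elimination thus finds $\mathbf s$, which proves property iv.

The failure probabilities in Steps 5–7 sum to $O(1/h)$, which is below $1/10$ for $h\ge C$. ∎
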